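# Likelihood ratio intervals and smoothed maximum likelihood estimators for the mixed case interval censoring model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonparametric maximum likelihood estimator (MLE) for interval censored data with a random number of observation times per subject, which may be arbitrarily close together. Under Lipschitz and positivity conditions, we prove that the likelihood ratio statistic for the value of the distribution function at a point has the same parameter-free limit as in the current status model. This gives confidence intervals without tuning parameters. Their length is $O_p(n^{-1/3})$, and $O_p((n\log n)^{-1/3})$ in the nonseparated case. The main tool is a linear representation of the MLE, uniform over weight functions of bounded variation, with remainder $O(n^{-2/3}(\log n)^5)$. It also yields the conjectured asymptotic normality of the smoothed MLE, the validity of its bootstrap, and the efficiency of smooth linear functionals in the mixed case.

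## 1. Introduction

In [8], the maximum smoothed likelihood estimator was shown to be asymptotically normal when each subject has two observation times, a positive distance apart. Three questions were left there. The first is the conjectured normal limit of the smoothed maximum likelihood estimator (SMLE). The second is the treatment of observation times which are not separated, or whose number is random. The third is the construction of confidence intervals. We address these questions through the ordinary MLE, also known as Turnbull's estimator [20].

We work in the mixed case model of [17]. An event time $X>0$ has distribution function $F_0$. Independently of $X$, a subject is examined at times $0<T_1<\dots<T_k<M$, where $k\ge1$ may be random. Put $T_0=0$ and $T_{k+1}=\infty$. We observe the pair $(L,R)=(T_i,T_{i+1})$ for which $T_i<X\le T_{i+1}$. Let $P$ be its law and $\mathbb P_n$ the empirical measure of $n$ independent copies. The MLE $\hat F_n$ is any maximizer of
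$$\ell_n(F)=\sum_{i=1}^n\log\{F(R_i)-F(L_i)\}$$
over the class $\mathcal F$ of nondecreasing functions with $F(0)=0$ and $F(\infty)=1$. Requiring right continuity would not change the maximum.

Fix $t_0\in(0,M)$. The likelihood ratio statistic for the hypothesis $F(t_0)=v$ is
$$\mathrm{LR}_n(v)=2\{\ell_n(\hat F_n)-\bar\ell_n(v)\},\qquad \bar\ell_n(v)=\max\{\ell_n(F):F\in\mathcal F,\ F(t_0)=v\}.$$
Let $K$ be a symmetric Lipschitz probability density vanishing outside $[-1,1]$, and let $K_b(u)=K(u/b)/b$. The SMLE with bandwidth $b$ is
$$\tilde F_n(t)=\int K_b(t-u)\hat F_n(u)\,du .$$

### 1.1. Inference for the current status model

If $k=1$, the MLE is the slope of an explicit convex minorant, and both statistics are well understood. The SMLE is asymptotically normal [13], and can be bootstrapped [10]. Banerjee and Wellner [1] proved that
$$\mathrm{LR}_n(F_0(t_0))\xrightarrow{\mathcal D}\mathbb D=\int\{\sigma(s)^2-\sigma_0(s)^2\}\,ds \tag{1.1}$$
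if $X$ and $T_1$ have positive continuous densities near $t_0$. Here $\sigma$ is the slope of the greatest convex minorant of $W(s)+s^2$, with $W$ a standard two-sided Brownian motion. For $\sigma_0$, one takes the minorants on the two half-lines separately, and replaces positive slopes on the left and negative slopes on the right by zero. The law of $\mathbb D$ contains no unknown parameters, so the test can be inverted to give confidence intervals.

### 1.2. Inference for more than one observation time

For $k\ge2$ the MLE has no explicit form. Its consistency in the mixed case is proved in [17]. For $k=2$, smooth functionals of the MLE are efficient [4, 5, 6]. For $k=2$ with separated observation times, [7] gives a uniform rate, the bound $\sup_t|\int_0^t(\hat F_n-F_0)|=O_p(n^{-1/2})$, and the limit law of $\hat F_n(t_0)$. The nonseparated case is discussed in [2, 9, 14, 15].

Asymptotic normality of the SMLE is supported by heuristics and simulations in [14], and is Conjecture 11.15 of [11]. Confidence intervals have been based on a pseudolikelihood, which treats the examinations of a subject as independent [18], and on a smoothed bootstrap [19]. To our knowledge, the limit of the likelihood ratio statistic itself has not been determined, even in the separated case with $k=2$.

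Let $g_1$ and $g_2$ be the densities of $T_1$ and $T_k$. Let $g(t,u)$, $t<u$, be the density of the expected number of pairs $(T_i,T_{i+1})$, $1\le i<k$, and put $g(u,t)=g(t,u)$. For $k=2$ this is the notation of [8]. Every observation time ends one interval and starts another, so the expected number of observation times has density
$$\nu(t)=g_1(t)+\int_0^tg(u,t)\,du=g_2(t)+\int_t^Mg(t,u)\,du. \tag{1.2}$$
The following condition is assumed in all our results.

**Condition 1.1.**

(i) On $[0,M]$, $F_0$ has a strictly positive Lipschitz density $f_0$. We allow $F_0(M)<1$.

(ii) The functions $g_1,g_2$ are Lipschitz on $[0,M]$, and $g$ is Lipschitz on $[0,M]^2$.

(iii) $\nu>0$ on $[0,M]$.

The conditions of Theorem 4.1 of [8] imply Condition 1.1. Parts (ii) and (iii) also hold for the order statistics of a fixed number of draws from a positive Lipschitz density. They hold as well for a Poisson process of visits with positive Lipschitz intensity, conditioned to be nonempty.

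The local information at resolution $b$ is
$$w_b(t)=\frac{g_1(t)}{F_0(t)}+\frac{g_2(t)}{1-F_0(t)}+\int_{|u-t|>b}\frac{g(t,u)}{|F_0(u)-F_0(t)|}\,du. \tag{1.3}$$
If $g(t_0,t_0)=0$, as in the separated case, then $w_b(t_0)\to w_0(t_0)\in(0,\infty)$ as $b\downarrow0$. In the nonseparated case $g(t_0,t_0)>0$, we have
$$w_b(t_0)\sim 2g(t_0,t_0)\log(1/b)/f_0(t_0).$$

In Section 2 we derive a uniform rate for the MLE from a maximum principle for the likelihood equations. In Section 3 we use this rate to linearize the equations (Theorem 3.1). In Section 4 we prove that (1.1) holds under Condition 1.1 (Theorem 4.1) and obtain the limit theory of the SMLE (Theorem 4.2). Proofs not given in the text are in the Appendix.

Several ingredients come from earlier work. The integral equation, and the idea of bounding its solution and derivative by a maximum principle, are from [4, 6]. The distinction between diagonal and off-diagonal terms is from [7], and a Lagrange multiplier for the restricted MLE is used for current status data in [12]. The barrier argument and the inequalities of Picone and Kato are standard tools for elliptic equations.

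## 2. Characterization of the MLE and uniform consistency

Theorems are stated on the original time scale. Elsewhere we apply the map $t\mapsto F_0(t)$, $\infty\mapsto1$. This leaves the likelihood unchanged, preserves Condition 1.1, and lets us take $X$ uniform. We write $x_0=F_0(t_0)$.

*We assume $F_0(M)=1$ until the last part of the Appendix, where this assumption is removed.* Functions in $\mathcal F$ are then defined on $[0,1]$, and our assumptions are invariant under the reflection $F\mapsto1-F(1-\cdot)$.

For an interval $(l,r)$, put $D=r-l$ and $\Delta\chi=\chi(r)-\chi(l)$. The interval is *inner* if $0<l<r<1$, and *outer* otherwise. We write $P[f;Q]$ for $\int_Qf\,dP$, and $\|\chi\|_V$ for the supremum norm of $\chi$ plus its total variation. The constants $c,C>0$ depend only on the model, $x_0$ and the kernel, and $n$ is always sufficiently large. Put
$$\delta=(n^{-1}\log n)^{1/3},\qquad \varepsilon=n^{-1/3}(\log n)^{3/2},\qquad\psi(x)=x(1-x),$$
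so that $\delta\log n=o(\varepsilon)$.

Let $\mu(Q)$ be the expected number of pairs $(T_i,T_{i+1})$, $0\le i\le k$, in $Q$. It has density $g$ on inner intervals, $g_1$ on $\{l=0\}$ and $g_2$ on $\{r=1\}$. By independence and telescoping,
$$dP=D\,d\mu,\qquad\int\Delta\chi\,d\mu=\chi(1)-\chi(0). \tag{2.1}$$
By (1.2), $g_1(0)>0$ and $g_2(1)>0$. Moreover,
$$q(x)=x^2g_1(x)+(1-x)^2g_2(x)+\int|x-y|g(x,y)\,dy\ \ge c, \tag{2.2}$$
since $q$ is continuous and $q(x)=0$ would imply $\nu(x)=0$.

For a given $F$ with finite log likelihood, define $S(\chi)=\mathbb P_n[\Delta\chi/\Delta F]$. We use the duality conditions in the following form.

**Lemma 2.1.** *Let $F$ maximize $\ell_n$ under the restriction $F(x_0)=v\in(0,1)$. There are numbers $\lambda_\pm$ with $v\lambda_-+(1-v)\lambda_+=1$ such that*
$$S(G)\le\lambda_-\{G(x_0)-G(0)\}+\lambda_+\{G(1)-G(x_0)\} \tag{2.3}$$
*for all nondecreasing $G$, with equality if $G=\varphi\circ F$ for a nondecreasing $\varphi$. For the unrestricted MLE the same holds with $\lambda_\pm=1$.*

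*The function $\bar\ell_n$ is concave and has supergradient $n\lambda$ at $v$, where $\lambda=\lambda_--\lambda_+$.*

In particular, for nondecreasing $\varphi$ and $G$,
$$S(\chi)\ge\lambda\chi(x_0)\qquad\text{if }\chi=\varphi\circ F-G\text{ and }\chi(0)=\chi(1)=0. \tag{2.4}$$
From now on, a *maximizer* $F$ is either an unrestricted MLE or a restricted MLE with $|v-x_0|\le\delta$. Its error is $e(x)=F(x)-x$.

Let $\mathcal Q$ be the class of sets $\{l\in I_1,\ r\in I_2,\ D\in I_3\}$, where the $I_i$ are intervals of any type, possibly single points. This is a Vapnik–Chervonenkis class. By the relative deviation inequalities ([3], Theorem 5.1), there is an absolute constant $C_0$ such that, for any law $P$ and with probability at least $1-n^{-2}$,
$$|(\mathbb P_n-P)Q|\le C_0\{\delta^3(PQ+\delta^3)\}^{1/2}\qquad\text{for all }Q\in\mathcal Q. \tag{2.5}$$
Let $\mathbb P_n^*$ be the empirical measure of $n$ draws from $\mathbb P_n$. Applying the inequality twice and enlarging $C_0$, we see that $\mathbb P_n^*$ also satisfies (2.5), with probability at least $1-2n^{-2}$.

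Without separation, the denominators $\Delta F$ in $S$ can be very small. We deal with this by taking $\varphi$ in (2.4) to be the *ramp on* $[y,y+\eta]$, that is, $\varphi(u)=\min\{1,(u-y)_+/\eta\}$. Then $\Delta(\varphi\circ F)/\Delta F\le1/\eta$, however small $\Delta F$ is. The next lemma applies this at a point where $F$ almost touches a parabola from below.

**Lemma 2.2.** *Let $F\in\mathcal F$, $0\le m\le1/8$, $|\beta-1|\le1/8$ and $0<3\eta\le\rho\le1$. Suppose that $0<\tau<1-\eta$, that $F(\tau)\ge\eta$, and that*
$$F(y)-F(\tau)\le\beta(y-\tau)-m(y-\tau)^2+\eta\qquad\text{for }y\in[0,1],\ |y-\tau|\le2\rho. \tag{2.6}$$
*Let $\varphi$ be the ramp on $[F(\tau)-\eta,F(\tau)]$. Put $\chi=\varphi\circ F-1_{(\tau+\eta,1]}$ and $J=[\tau-3\eta,\tau+\eta]$.*

*Then $1_{[\tau,\tau+\eta]}\le\chi\le1_J$, $\chi(0)=\chi(1)=0$ and $\|\chi\|_V\le3$. Every interval with $D\le\rho$ and $\Delta F>0$ satisfies*
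$$\frac{\Delta\chi}{\Delta F}\le\frac{\Delta\chi}{\beta D}1_{\{D>20\eta\}}-\frac m2\{\chi(l)+\chi(r)\}+C\eta\,\frac{1_J(l)+1_J(r)}{(D\vee\eta)^2}. \tag{2.7}$$

By (2.1), the first term on the right has mean close to zero. The second gives a negative drift, which contradicts (2.4) if $m$ is large enough. This leads to the following bound.

**Lemma 2.3.** *If (2.5) holds, every maximizer satisfies $\|e\|_\infty\le C\delta\log n\le\varepsilon/4$.*

The Borel–Cantelli lemma now gives a uniform rate.

**Theorem 2.1 (Uniform rate of the MLE).** *For each $M'<M$, with probability one,*
$$\sup_{t\le M'}|\hat F_n(t)-F_0(t)|=O\big(n^{-1/3}(\log n)^{4/3}\big).$$
*If $F_0(M)=1$, the supremum may be taken over $[0,M)$.*

## 3. The integral equation and a linear representation

Put
$$\kappa(x)=\frac{g_1(x)}x+\frac{g_2(x)}{1-x},\qquad j_b(x,y)=\frac{g(x,y)}{|x-y|}1_{\{|x-y|>b\}}.$$
On the uniform scale, (1.3) reads $w_b(x)=\kappa(x)+\int j_b(x,y)\,dy$. Define
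$$\mathcal L_b\phi(x)=\kappa(x)\phi(x)+\int\{\phi(x)-\phi(y)\}j_b(x,y)\,dy.$$
For $k=2$, $\mathcal L_0\phi=a$ is the integral equation of [4, 6, 8].

We solve the truncated equation $\mathcal L_\varepsilon\phi=a$ on $(0,1)$, with $\phi(0)=\phi(1)=0$. Let $\theta_{a,n}=0$ on inner intervals with $D\le\varepsilon$, and $\theta_{a,n}=\Delta\phi/D$ on all other intervals. By the symmetry of $j_\varepsilon$,
$$P[\theta_{a,n}\Delta\chi/D]=\int a\chi\,dx\qquad\text{for bounded }\chi\text{ with }\chi(0)=\chi(1)=0. \tag{3.1}$$

**Lemma 3.1.** *For each bounded Borel function $a$, the equation $\mathcal L_\varepsilon\phi=a$ has a unique solution with $\phi/\psi$ bounded. It satisfies*
$$|\phi|\le C\|a\|_\infty\psi,\qquad|\theta_{a,n}|\le C\|a\|_\infty/\varepsilon,\qquad\|\phi\|_2^2+P\theta_{a,n}^2\le C\|a\|_2^2 .$$
*If $a$ is Lipschitz, so is $\phi$. In that case, with $\Omega=1/(\psi+\varepsilon)$,*
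$$\int|\phi'|\,\Omega\,dx\le C\|a\|_V\log n. \tag{3.2}$$

The submodel $F_s(x)=x+s\chi(x)$, with $\chi$ Lipschitz and $\chi(0)=\chi(1)=0$, has score $\Delta\chi/D$. The closure $\mathcal T$ of these scores in $L_2(P)$ is the tangent space for $F$. It is orthogonal to the scores for the law of the observation times, since its elements have conditional mean zero given these times.

Let $\theta_a$ be the projection of $\theta_{a,n}$ on $\mathcal T$. It is the unique element of $\mathcal T$ satisfying (3.1) for Lipschitz $\chi$. Hence it does not depend on $n$, it is the efficient influence function of $F\mapsto\int aF\,dx$, and $P\theta_a^2\le C\|a\|_2^2$.

A weight function $a$ on the original scale corresponds to $(a/f_0)\circ F_0^{-1}$ on the uniform scale. Their norms are comparable, and we use the symbols $\theta_{a,n}$ and $\theta_a$ on both scales.

**Theorem 3.1 (Linear representation of the MLE).** *With probability at least $1-n^{-2}$, simultaneously for all $a$ of bounded variation,*
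$$\Big|\int_0^Ma(t)\{\hat F_n(t)-F_0(t)\}\,dt-(\mathbb P_n-P)\theta_{a,n}\Big|\le C\|a\|_V\,n^{-2/3}(\log n)^5. \tag{3.3}$$
*The same inequality holds for the bootstrap MLE and $\mathbb P_n^*$, with probability at least $1-2n^{-2}$. Moreover,*
$$P(\theta_{a,n}-\theta_a)^2\le C\|a\|_V^2\,n^{-1/3}(\log n)^{5/2}. \tag{3.4}$$
*Consequently, for any nonrandom sequence $a_n$ of bounded variation,*
$$\int_0^M a_n(\hat F_n-F_0)\,dt=(\mathbb P_n-P)\theta_{a_n}+O_p\big(\|a_n\|_V\,n^{-2/3}(\log n)^5\big). \tag{3.5}$$

This plays the role that the Kiefer–Wolfowitz theorem [16] plays for the Grenander estimator. The proof shows that (3.3) holds for every maximizer, restricted or not, whenever (2.5) holds. It consists of integrating the following relation against $\phi'(x)$.

**Lemma 3.2.** *Let $H_x=1\{l<x\le r,\ D>\varepsilon\}$. If (2.5) holds, then, uniformly over maximizers and $x\in(0,1)$,*
$$P[H_x\Delta e/D^2]=(\mathbb P_n-P)[H_x/D]+O\big(\varepsilon^2\Omega(x)\log n\big). \tag{3.6}$$

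**Corollary 3.1.** *For each $a$ of bounded variation, $\int_0^Ma\hat F_n\,dt$ is an asymptotically normal and efficient estimator of $\int_0^MaF_0\,dt$. The process*
$$t\mapsto\sqrt n\int_0^t\{\hat F_n(u)-F_0(u)\}\,du$$
*converges in $C[0,M]$ to the centered Gaussian process with covariance $P[\theta_{1_{[0,s]}}\theta_{1_{[0,t]}}]$.*

## 4. Asymptotic distribution

### 4.1. Main results and road map

**Theorem 4.1 (The likelihood ratio statistic).** *Let Condition 1.1 hold and let $t_0\in(0,M)$. Then*
$$\mathrm{LR}_n(F_0(t_0))\xrightarrow{\mathcal D}\mathbb D .$$
*If $u>0$ is a continuity point of the law of $\mathbb D$, then $\{v\in(0,1):\mathrm{LR}_n(v)\le u\}$ is an interval which covers $F_0(t_0)$ with probability tending to $\Pr(\mathbb D\le u)$. Its length is $O_p(n^{-1/3})$, and $O_p((n\log n)^{-1/3})$ if $g(t_0,t_0)>0$.*

**Remark 4.1.** The same critical value serves for every observation scheme satisfying Condition 1.1. One does not have to estimate $f_0$ or $g$, or know whether the scheme is separated. For $k=2$, the two bounds on the length are the minimax rates for estimating $F_0(t_0)$; see [2, 14].

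**Theorem 4.2 (The SMLE).** *Let Condition 1.1 hold, let $t_0\in(0,M)$, and let $b=b_n\to0$ with $n^{1/3}b/(\log n)^{11}\to\infty$.*

(i) *We have*
$$\sqrt{nb\,w_b(t_0)}\Big\{\tilde F_n(t_0)-\int K_b(t_0-u)F_0(u)\,du\Big\}\xrightarrow{\mathcal D}N\Big(0,\int K^2\Big).$$

(ii) *Let $\tilde F_n^*$ be the SMLE computed from $\mathbb P_n^*$. The conditional law of $\sqrt{nb\,w_b(t_0)}\{\tilde F_n^*(t_0)-\tilde F_n(t_0)\}$ converges in probability to the same limit.*

(iii) *If $K'$ is Lipschitz, the density estimator $\tilde F_n'$ satisfies*
$$\sqrt{nb^3w_b(t_0)}\Big\{\tilde F_n'(t_0)-\int K_b(t_0-u)f_0(u)\,du\Big\}\xrightarrow{\mathcal D}N\Big(0,\int (K')^2\Big).$$

**Remark 4.2.** If $f_0'(t_0)$ exists, the centering in (i) equals
$$F_0(t_0)+\tfrac12b^2f_0'(t_0)\int u^2K(u)\,du+o(b^2).$$
In the separated case with $k=2$, $1/w_0(t_0)$ is the constant $d_{F_0}(t_0)/\sigma_1(t_0)$ of [8]. Taking $b\asymp n^{-1/5}$ therefore proves Conjecture 11.15 of [11], in the form displayed in Section 1.2 of [8], under the conditions of Theorem 4.1 of that paper. In the nonseparated case, the choice $b\asymp(n\log n)^{-1/5}$ gives the faster rate $(n\log n)^{-2/5}$.

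Theorem 4.2 follows from (3.5), because $\mathcal L_0$ acts on a narrow kernel almost as multiplication by $w_b(x_0)$.

For Theorem 4.1 we study the multiplier $\lambda$ of Lemma 2.1 as a function of $v$, and recover the likelihood ratio by integration. The advantage is that, by (2.4), $\lambda$ can be bounded on both sides using only intervals with an endpoint near $x_0$.

Put $\gamma=g(x_0,x_0)$ and
$$\rho=n^{-1/3}(\log n)^8,\qquad w=w_\rho(x_0),\qquad d=(nw)^{-1/3},\qquad\zeta=wd^2=\frac1{nd}.$$
Then $w\asymp1$ if $\gamma=0$, and $w\asymp\log n$ if $\gamma>0$. In both cases $\zeta\ge cn^{-2/3}$. The number $d$ is the local scale for $x$ and $v$, and $\zeta$ is the scale for $\lambda$. We also put
$$N=\{x:|x-x_0|\le n^{-1/3}(\log n)^{10}\},\qquad\eta=\begin{cases}\varepsilon/16,&\gamma=0,\\ d(\log n)^{1/10},&\gamma>0,\end{cases}$$
and $J_0=[x_0-5\eta,x_0+5\eta]$. Note that $10\eta\le\varepsilon$ and that $\Gamma=\eta/d\to\infty$.

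A *test function* is a function $\chi$ with $\|\chi\|_V\le3$ which vanishes outside an interval $J\subset N$ of length at most $10\eta$. Define
$$\xi_n(\chi)=(\mathbb P_n-P)[\Delta\chi/D;\,D>\rho],\qquad W_n(s)=\zeta^{-1}\xi_n\big(1_{[0,x_0+sd]}-1_{[0,x_0]}\big).$$

The first lemma treats the intervals longer than $\rho$. Here Theorem 3.1 removes the off-diagonal term.

**Lemma 4.1.** *With probability tending to one, uniformly over maximizers and test functions,*
$$\mathbb P_n[\Delta\chi/\Delta F;\,D>\rho]=\xi_n(\chi)-w\int\chi e\,dx+o(\zeta). \tag{4.1}$$

**Lemma 4.2.** *The process $W_n$ converges in distribution to $W$, uniformly on compact sets. For each $i\ge2$ and each interval $I\subset N$ with $|I|\ge d$,*
$$E\sup_{I'\subset I}|\xi_n(1_{I'})/\zeta|^i\le C_i(|I|/d)^{i/2}, \tag{4.2}$$
*where the supremum is over subintervals.*

A local version of the barrier argument shows that the shorter intervals are negligible.

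**Lemma 4.3.** *With probability tending to one, every restricted maximizer with $|v-x_0|<\eta$ satisfies $|e|\le4\eta$ on $[x_0-2\rho,x_0+2\rho]$. Moreover, uniformly over these maximizers and over test functions vanishing outside $J_0$,*
$$S(\chi)=\xi_n(\chi)-w\int\chi e\,dx+o(\zeta). \tag{4.3}$$

Let $\Lambda_n(z)$ be the value of $\lambda/\zeta$ for the restriction $v=x_0+zd$, and define
$$\Lambda(z)=\inf_{s\ge0}\{W(s)+\tfrac12s^2-zs\}-\inf_{s\le0}\{W(s)+\tfrac12s^2-zs\}. \tag{4.4}$$

**Lemma 4.4.** *The finite-dimensional distributions of $\Lambda_n$ converge to those of $\Lambda$.*

**Proof of Theorem 4.1.** By Lemma 2.1 and $nd=1/\zeta$, the function $\Lambda_n$ is nonincreasing and
$$\Pi_n(z):=\bar\ell_n(x_0+zd)-\bar\ell_n(x_0)=\int_0^z\Lambda_n(y)\,dy .$$
In (4.4), the first infimum is nonincreasing in $z$ and tends to $-\infty$ as $z\to\infty$. The second is nondecreasing and tends to $-\infty$ as $z\to-\infty$. Both are continuous. Hence $\Lambda$ is continuous and nonincreasing, and $\Pi(z)=\int_0^z\Lambda$ tends to $-\infty$ as $|z|\to\infty$.

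Monotonicity turns Lemma 4.4 into convergence in distribution of $\Pi_n$ to $\Pi$, uniformly on compact sets. By concavity, for each $u>0$ the set $\{\Pi_n\ge-u\}$ is bounded in probability. Since $\mathrm{LR}_n(x_0+zd)=2\{\sup\Pi_n-\Pi_n(z)\}$, the confidence set is an interval of length $O_p(d)$, and
$$\mathrm{LR}_n(x_0)\xrightarrow{\mathcal D}2\sup_z\Pi(z).$$
This limit is the same for all models satisfying Condition 1.1. One of these is the current status model with uniform $X$ and $T_1$, so by (1.1) the limit has the law of $\mathbb D$. ∎

## 5. Concluding remarks and open problems

Likelihood ratio intervals, the SMLE with its bootstrap, and efficient estimation of smooth linear functionals all carry over from current status data to the mixed case, with or without separation. The observation scheme enters the local limits only through the scale factor (1.3), and this factor cancels in the likelihood ratio.

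We have not optimized the powers of $\log n$. The error bounds behind Theorem 4.1 decrease only logarithmically, and we make no claim about coverage in small samples. The uniformity in (3.3) should be useful for simultaneous confidence bands based on the SMLE, which we have not studied.

Condition 1.1 excludes observation densities with jumps, and densities $f_0$ which vanish at an endpoint. It also excludes densities $g$ which are unbounded near the diagonal. In that last situation the short intervals need not be negligible, and we do not know whether the limit $\mathbb D$ persists.

## Appendix

We first record two consequences of (2.5). A function $u$ of bounded variation on an interval is a signed mixture of indicators of subintervals, with total weight at most $C\|u\|_V$. Also, for $i=1,2,3$ and $s_0>0$,
$$(D\vee s_0)^{-i}=i\int_{s_0}^\infty s^{-i-1}1_{\{D\le s\}}\,ds.$$
For $Q\in\mathcal Q$, put $\pi(s)=P(Q,\,D\le s)+\delta^3$. Then (2.5) implies
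$$\mathbb P_n[(D\vee s_0)^{-i};Q]\le C\int_{s_0}^\infty s^{-i-1}\pi(s)\,ds \tag{A.1}$$
and
$$\big|(\mathbb P_n-P)[u_1(l)u_2(r)D^{-i};Q,\,D>s_0]\big|\le C\|u_1\|_V\|u_2\|_V\int_{s_0}^\infty s^{-i-1}\{\delta^3\pi(s)\}^{1/2}ds. \tag{A.2}$$
The norms are taken on the intervals to which $Q$ restricts $l$ and $r$. The functions $u_1,u_2$ may depend on the data.

**Proof of Lemma 2.1.** Put $F_-=F\wedge v$, $\lambda_-=S(F_-)/v$ and $\lambda_+=S(F-F_-)/(1-v)$. The relation between $\lambda_-$ and $\lambda_+$ is $S(F)=1$.

Let $G$ be nondecreasing, with $G(0)=0$ and $G=v$ on $[x_0,1]$. Then $F+s(G-F_-)$ is feasible for $0\le s\le1$. Differentiation at $s=0$ gives $S(G)\le v\lambda_-$. The same argument applies to the right of $x_0$. Every nondecreasing function is a constant plus a nonnegative combination of functions of these two types, so (2.3) follows. In the unrestricted case, use $F+s(G-F)$ with $G\in\mathcal F$.

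Only finitely many values of $\varphi$ enter (2.3), so we may take $\varphi$ Lipschitz, with constant $A$ say. The inequalities for $\varphi\circ F$ and $AF-\varphi\circ F$ add up to an equality, so both are equalities.

Finally, if $G\in\mathcal F$ and $G(x_0)=v'$, then $\log y\le y-1$ gives
$$\ell_n(G)-\ell_n(F)\le n\{S(G)-1\}\le n\lambda(v'-v).$$
So $\bar\ell_n$ has the stated supergradient at every point, and is therefore concave. ∎

**Proof of Lemma 2.2.** If $\tau\ge3\eta$, then (2.6) gives $F(\tau-3\eta)<F(\tau)-\eta$. So $\chi$ vanishes to the left of $J$, increases to $1$, equals $1$ on $[\tau,\tau+\eta]$ and vanishes afterwards. This proves the statements about $\chi$.

If $D\le20\eta$, the left side of (2.7) is at most $1/\eta$, and is zero unless $l$ or $r$ lies in $J$. So (2.7) holds.

If $D>20\eta$, at most one endpoint lies in $J$. Note that $F>F(\tau)-\eta$ wherever $\chi>0$. If $\chi(r)>0$, then (2.6) at $y=l$ gives
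$$\Delta F\ge\beta(\tau-l)+m(\tau-l)^2-2\eta\ge\beta D+mD^2-7\eta .$$
Hence $1/\Delta F\le1/(\beta D)-m/2+C\eta/D^2$. If $\chi(l)>0$, then (2.6) at $y=r$ gives $\Delta F\le\beta D-mD^2+7\eta$. Hence $1/\Delta F\ge1/(\beta D)+m/2-C\eta/D^2$. In both cases (2.7) follows. ∎

**Proof of Lemma 2.3.** Put $B(x)=x+m\psi(x)$, with $m=C_1\delta\log n$ and $C_1$ to be chosen. Suppose that $\sup(F-B)>20\delta$, and choose $\tau$ with
$$F(\tau)-B(\tau)>\max\{20\delta,\ \sup(F-B)-\delta\}.$$
Then $0<\tau<1-20\delta$, and (2.6) holds with $\eta=\delta$, $\rho=1$ and $\beta=B'(\tau)$. Take $\chi$ and $J$ from Lemma 2.2. Wherever $\chi>0$, we have $e>18\delta$. In the restricted case this forces $\chi(x_0)=0$. So (2.4) gives $S(\chi)\ge0$ in both cases.

*Inner intervals.* For the sets of inner intervals with $l\in J$, or with $r\in J$, we have $\pi(s)\le C\delta s^2$ for $s\ge\delta$. By (A.1), the last term in (2.7) contributes $O(\delta^2\log n)$. By (A.2) and (2.5), we can replace $\mathbb P_n$ by $P$ in the other two terms at the same cost. Dropping the restriction $D>20\delta$ then costs $O(\delta^2)$. So the inner intervals contribute to $S(\chi)$ at most
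$$\frac1\beta\int_{\rm inner}\Delta\chi\,d\mu-\frac m2\iint\chi(x)|x-y|g(x,y)\,dy\,dx+C\delta^2\log n .$$

*Outer intervals.* Put $u_0=B(\tau)+6\delta$ and $u_1=1-B(\tau)-6\delta$. Then $u_0\asymp\tau+\delta$ and $u_1\asymp1-\tau$, and both lie in $[\delta,1]$. If $l=0$ and $\chi(r)>0$, then $\Delta F\ge u_0$. If $r=1$ and $\chi(l)>0$, then $\Delta F\le u_1$.

We have $B(\tau)=\beta\tau+m\tau^2$ and $1-B(\tau)=\beta(1-\tau)-m(1-\tau)^2$. Hence, for $x\in J\cap[0,1]$,
$$\frac x{u_0}\le\frac1\beta-\frac{mx^2}2-\frac\delta{2u_0},\qquad\frac{1-x}{u_1}\ge\frac1\beta+\frac{m(1-x)^2}2+\frac\delta{2u_1}.$$
By (2.5), $|(\mathbb P_n-P)[\chi(r);l=0]|\le C\delta^2u_0^{1/2}$. So the intervals with $l=0$ contribute at most
$$\int\chi g_1\Big(\frac1\beta-\frac{mx^2}2\Big)dx-\frac\delta{2u_0}\int\chi g_1\,dx+\frac{C\delta^2}{\sqrt{u_0}}.$$
The last two terms add up to at most $C\delta^2$. This is clear if $u_0$ exceeds a small constant. Otherwise $\int\chi g_1\ge c\delta$, since $g_1(0)>0$, and $Cu_0^{-1/2}-cu_0^{-1}$ is bounded above.

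In the same way, using $g_2(1)>0$, the intervals with $r=1$ contribute at most
$$-\int\chi g_2\Big(\frac1\beta+\frac{m(1-x)^2}2\Big)dx+C\delta^2 .$$

Adding the three bounds, the terms with $1/\beta$ cancel by (2.1). By (2.2),
$$0\le S(\chi)\le-\frac m2\int\chi q\,dx+C\delta^2\log n\le(C-cC_1)\delta^2\log n,$$
where $c$ and $C$ do not depend on $C_1$. For large $C_1$ this is a contradiction. Hence $e\le m/4+20\delta$. The lower bound follows by reflection. ∎

**Proof of Lemma 3.1.** We have
$$\frac{\psi(x)-\psi(y)}{|x-y|}=\operatorname{sign}(x-y)(1-2x)+|x-y|.$$
We use this for $0<y<1$, and for $y=0,1$ in the term $\kappa\psi$. The multiples of $1-2x$ cancel by (1.2), and we get
$$\mathcal L_0\psi(x)=xg_1(x)+(1-x)g_2(x)+\int|x-y|g(x,y)\,dy\ge q(x).$$
Truncation changes this by $O(\varepsilon)$. Therefore
$$c\le\mathcal L_\varepsilon\psi\le w_\varepsilon\psi\le C\log n. \tag{A.3}$$

Write the equation as
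$$\phi(x)=\Big\{a(x)+\int j_\varepsilon(x,y)\phi(y)\,dy\Big\}\Big/w_\varepsilon(x). \tag{A.4}$$
By (A.3), the right side is a contraction for the norm $\|\phi/\psi\|_\infty$, and it maps the set $\{|\phi|\le\|a\|_\infty\psi/c\}$ into itself. This gives existence, uniqueness and the two supremum bounds.

Picone's inequality $(\Delta\phi)^2\ge\Delta\psi\,\Delta(\phi^2/\psi)$ is checked by expanding both sides. With (3.1), it gives
$$\int a\phi\,dx=P\theta_{a,n}^2\ge\int\frac{\phi^2}\psi\,\mathcal L_\varepsilon\psi\,dx\ge c\|\phi\|_2^2 .$$
The $L_2$ bounds now follow from the Cauchy–Schwarz inequality.

Let $a$ be Lipschitz. For fixed $n$, the map $x\mapsto j_\varepsilon(x,\cdot)$ is Lipschitz into $L_1$. The function $1/w_\varepsilon$ is also Lipschitz, by (A.3) and $|\kappa'|\le C/\psi^2$. So $\phi$ is Lipschitz, by (A.4).

Substitute $y=x+s$ in the definition of $\mathcal L_\varepsilon\phi$ and differentiate with respect to $x$. The factor $1_{\{|s|>\varepsilon\}}/|s|$ does not depend on $x$. The change of $g(x,x+s)$ contributes $O(\|a\|_\infty\log n)$. The term $\kappa'\phi$ and the moving limits of integration contribute $O(\|a\|_\infty/\psi)$. Thus, almost everywhere,
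$$\mathcal L_\varepsilon\phi'=h,\qquad|h|\le|a'|+C\|a\|_\infty(\log n+1/\psi).$$
The triangle inequality gives Kato's inequality $\mathcal L_\varepsilon|\phi'|\le|h|$. Put $\psi_1=\psi+\min(\psi/\varepsilon,1)$. Multiplying by $\psi_1$ and using symmetry, we obtain
$$\int|\phi'|\,\mathcal L_\varepsilon\psi_1\,dx\le\int|h|\psi_1\,dx\le C\|a\|_V\log n.$$
Where $\psi\le\varepsilon$, we have $\mathcal L_\varepsilon\min(\psi/\varepsilon,1)\ge\mathcal L_\varepsilon\psi/\varepsilon\ge c/\varepsilon$. Elsewhere the same expression is at least $\kappa$. Since $1+\kappa\ge c/\psi$, it follows that $\mathcal L_\varepsilon\psi_1\ge c\,\Omega$. This proves (3.2). ∎

**Proof of Lemma 3.2.** Write $\Omega=\Omega(x)\ge1$, $R_x=\varepsilon^2\Omega\log n$ and $J=[x-2\varepsilon,x+2\varepsilon]\cap(0,1)$. For $s\ge\varepsilon$,
$$\mu(l\in J\text{ or }r\in J,\ D\le s)\le C\varepsilon s\Omega,\qquad\mu([l,r]\cap J\ne\emptyset,\ D\le s)\le Cs^2\Omega. \tag{A.5}$$
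For inner intervals this follows from the boundedness of $g$. Outer intervals contribute at most $C\varepsilon$ and $Cs$, respectively. They occur only if $\min(x,1-x)\le3s$, and then $s\Omega\ge1/4$. The corresponding bounds for $P$ have an extra factor $s$.

By Lemma 2.3, for $D>\varepsilon$,
$$\frac1{\Delta F}=\frac1D+O\Big(\frac\varepsilon{D^2}\Big)=\frac1D-\frac{\Delta e}{D^2}+O\Big(\frac{\varepsilon^2}{D^3}\Big). \tag{A.6}$$

*Step 1: we show that $\mathbb P_n[H_x/\Delta F]=1+O(R_x)$.* Let $\varphi$ be the ramp on a subinterval of $[0,1]$ of length $\varepsilon$ containing $x$. In the restricted case, choose this subinterval inside $[0,v]$ or inside $[v,1]$. By Lemma 2.1, $S(\varphi\circ F)$ equals $\lambda_-$ or $\lambda_+$, respectively. The function $\chi=1_{[x,1]}-\varphi\circ F$ vanishes outside $J$ and has $\|\chi\|_V\le3$. We have
$$\mathbb P_n[H_x/\Delta F]-\lambda_\pm=\mathbb P_n[\Delta\chi/\Delta F;D>\varepsilon]-\mathbb P_n[\Delta(\varphi\circ F)/\Delta F;D\le\varepsilon].$$
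The last integrand lies in $[0,1/\varepsilon]$ and vanishes unless $[l,r]$ meets $J$. So the last term is $O(\varepsilon^2\Omega)$.

In the first term on the right, we replace $\Delta F$ by $D$, using (A.6) and (A.1). We then replace $\mathbb P_n$ by $P$, using (A.2). Since $\pi(s)\le C\varepsilon s^2\Omega$, both replacements cost $O(R_x)$. What remains is, by (2.1) and (A.5),
$$\int_{D>\varepsilon}\Delta\chi\,d\mu=-\int_{D\le\varepsilon}\Delta\chi\,d\mu=O(\varepsilon^2\Omega).$$
Thus $\mathbb P_n[H_x/\Delta F]=\lambda_\pm+O(R_x)$. In the restricted case both signs are available at $x=v$, so $\lambda_--\lambda_+=O(\varepsilon^2\log n)$. Since $v\lambda_-+(1-v)\lambda_+=1$, the claim follows.

*Step 2: expansion.* Insert the second expansion in (A.6) into $\mathbb P_n[H_x/\Delta F]$. The remainder contributes $O(R_x)$, by (A.1) with $\pi(s)\le Cs^3\Omega$. Also $P[H_x/D]=1+O(\varepsilon^2\Omega)$, by (2.1) and (A.5). It therefore remains to show that
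$$(\mathbb P_n-P)[H_x\Delta e/D^2]=O(R_x).$$
Since $F$ is monotone and $\|e\|_\infty\le\varepsilon/4$, we have $\|e\|_V\le C\varepsilon$ on every interval of length $\varepsilon$.

Consider the term with $e(r)$, and recall that $e(1)=0$. Divide $[x,1)$ into successive blocks of length at most $\varepsilon$, all but the last of length exactly $\varepsilon$. If $H_x=1$ and $r$ lies in the $i$th block, then $D>i\varepsilon/2$. For this set of intervals, $\pi(s)\le C\varepsilon s^2\Omega$ when $s\ge\varepsilon/2$, as in (A.5). By (A.2), the block contributes at most
$$C\varepsilon\int_{i\varepsilon/2}^\infty s^{-2}(\delta^3\varepsilon\Omega)^{1/2}\,ds\le C\varepsilon^2\Omega/i .$$
The sum over the blocks is $O(R_x)$. The term with $e(l)$ is symmetric. ∎

**Proof of Theorem 3.1.** Assume (2.5), let $F$ be a maximizer, and first let $a$ be Lipschitz. We have $\int H_x\phi'(x)\,dx=\Delta\phi\,1_{\{D>\varepsilon\}}$. So (3.6) and (3.2) give
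$$P[\theta_{a,n}\Delta e/D;\,D>\varepsilon]=(\mathbb P_n-P)[\theta_{a,n};\,D>\varepsilon]+O\big(\|a\|_V\varepsilon^2(\log n)^2\big).$$
On inner intervals with $D\le\varepsilon$ we have $\theta_{a,n}=0$, and on outer intervals $|\theta_{a,n}|\le C\|a\|_\infty$. Hence removing the restriction $D>\varepsilon$ changes each side by $O(\|a\|_\infty\varepsilon^2)$. By (3.1), the left side becomes $\int ae\,dx$. This proves (3.3). Since only (2.5) was used, the argument also applies to $\mathbb P_n^*$.

Since $\Delta\phi/D\in\mathcal T$, the projection property gives
$$P(\theta_{a,n}-\theta_a)^2\le P(\theta_{a,n}-\Delta\phi/D)^2\le C\int_0^\varepsilon\!\!\int_0^{1-s}\frac{\{\phi(x+s)-\phi(x)\}^2}s\,dx\,ds\le C\varepsilon\|\phi\|_\infty\|\phi'\|_1 .$$
By Lemma 3.1, this proves (3.4).

A general $a$ of bounded variation is the pointwise limit of piecewise linear interpolants $a_i$ with $\|a_i\|_V\le\|a\|_V$. To see this, use nested partitions which become dense and eventually contain each discontinuity. By Lemma 3.1, the solutions converge in $L_2$ and $\theta_{a_i,n}\to\theta_{a,n}$ in $L_2(P)$. By (A.4), the convergence is also pointwise. So (3.3) and (3.4) pass to the limit. Chebyshev's inequality gives (3.5). ∎

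**Proof of Corollary 3.1.** By (3.5), the estimator is asymptotically linear with the efficient influence function. This gives the first statement and the finite-dimensional limits.

Let $Z_n(t)=\sqrt n(\mathbb P_n-P)\theta_{1_{[0,t]},n}$. By Lemma 3.1, if $|t-s|\ge n^{-1/3}$,
$$E|Z_n(t)-Z_n(s)|^4\le C\Big\{|t-s|^2+\frac{|t-s|}{n\varepsilon^2}\Big\}\le C|t-s|^2 .$$
By Kolmogorov's criterion, the linear interpolation of $Z_n$ on a regular grid with mesh between $n^{-1/3}$ and $2n^{-1/3}$ is tight. By (3.3) and Lemma 2.3, its uniform distance to the process in the corollary is $o_p(1)$. ∎

**Proof of Theorem 4.2.** We use the estimate
$$|w_b(x)-w_b(x_0)|\le C|x-x_0|\log(1/b) \tag{A.7}$$
for small $b$ and $x$ near $x_0$. It follows by substituting $y=x+s$ in the definition of $w_b$.

On the uniform scale, the weight function is $a_n=\{K_b(t_0-\cdot)/f_0\}\circ F_0^{-1}$. It vanishes outside $[x_0-Ab,x_0+Ab]$ for some constant $A$, is bounded by $C/b$, and has Lipschitz constant at most $C/b^2$. Moreover, $b\|a_n\|_2^2\to\int K^2/f_0(t_0)$. Write $\bar w=w_b(x_0)$ on the uniform scale. Then $c\le\bar w\le C\log n$, and the factor $w_b(t_0)$ in the theorem is asymptotic to $f_0(t_0)\bar w$.

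Put $h_n=\mathcal L_0a_n-\bar wa_n$. For $|x-x_0|\le2Ab$,
$$h_n(x)=\{w_b(x)-\bar w\}a_n(x)+\int_{|y-x|\le b}\{a_n(x)-a_n(y)\}j_0(x,y)\,dy-\int a_n(y)j_b(x,y)\,dy,$$
which is $O(\log(1/b)+\gamma/b)$. For other $x$ we have $h_n(x)=-\int a_n(y)j_0(x,y)\,dy$, which is $O(1+\gamma/|x-x_0|)$. Therefore
$$\|h_n\|_2^2\le C(1+\gamma^2/b)=o(\bar w/b),$$
because $\bar w\to\infty$ when $\gamma>0$.

The score $s_n=\Delta a_n/D$ belongs to $\mathcal T$ and satisfies $P[s_n\Delta\chi/D]=\int\chi\,\mathcal L_0a_n\,dx$ for Lipschitz $\chi$ vanishing at $0$ and $1$. Hence
$$s_n=\bar w\,\theta_{a_n}+\theta_{h_n},\qquad P\theta_{h_n}^2=o(\bar w/b),\qquad Ps_n^2=\bar w\|a_n\|_2^2+\int a_nh_n\,dx\sim\bar w\|a_n\|_2^2 .$$
The last step uses $|\int a_nh_n|\le C(b+\gamma^2)^{1/2}/b=o(\bar w/b)$.

By the condition on $b$, the remainder in (3.5) is $o_p((nb\bar w)^{-1/2})$. So
$$\sqrt{nb\bar w}\int a_ne\,dx=\sqrt{nb/\bar w}\,(\mathbb P_n-P)s_n+o_p(1).$$
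The summands on the right have mean zero and are bounded by $C(nb^3)^{-1/2}\to0$. The Lindeberg theorem gives (i).

For (ii), subtract the two versions of (3.3). For nonrandom $f$ we have $E\{(\mathbb P_n^*-\mathbb P_n)f\}^2\le Pf^2/n$. So the same approximations leave the term $\sqrt{nb/\bar w}\,(\mathbb P_n^*-\mathbb P_n)s_n$. By Chebyshev's inequality and the bound on the summands, the empirical variance of $s_n$ is $\{1+o_p(1)\}Ps_n^2$. The Lindeberg theorem now applies conditionally.

Part (iii) follows from the proof of (i) with $K'$ in place of $K$. That proof used neither the sign nor the symmetry of the kernel. ∎

**Proof of Lemma 4.1.** Assume (2.5). Put $\omega=(\varepsilon/\rho)^{1/2}=(\log n)^{-13/4}$, so that $\varepsilon^2\omega=o(\zeta)$. We insert the second expansion in (A.6) into the left side of (4.1), and show that all errors are $O(\varepsilon^2\omega)$.

By (A.1), the remainder contributes $O(\varepsilon^3/\rho)$. The term $\Delta\chi/D$ gives $\xi_n(\chi)$ plus its mean. By (2.1), this mean is
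$$-\int\chi(x)\int_0^\rho\{g(x-s,x)-g(x,x+s)\}\,ds\,dx=O(\varepsilon\rho^2). \tag{A.8}$$

Next consider $(\mathbb P_n-P)[\Delta\chi\,\Delta e/D^2;D>\rho]$. One endpoint lies in $J$. Divide the range of the other endpoint into the points $0$ and $1$ and blocks of length at most $\varepsilon$. The $i$th block from $J$ contributes only if $i\ge c\rho/\varepsilon$. On it, $D\ge ci\varepsilon$ and $\pi(s)\le Ci\varepsilon^3$. By (A.2), it contributes $O(\varepsilon^2i^{-3/2})$, while the outer intervals contribute $O(\varepsilon^3)$. The sum is $O(\varepsilon^2\omega)$.

Finally, with $a_x=j_\rho(x,\cdot)$,
$$P[\Delta\chi\,\Delta e/D^2;D>\rho]=\int\chi(x)\Big\{w_\rho(x)e(x)-\int a_x(y)e(y)\,dy\Big\}dx .$$
By (A.7), we may replace $w_\rho(x)$ by $w$. It remains to show that $\sup_{x\in N}|\int a_xe|=O(\varepsilon\omega)$.

We have $\|a_x\|_V\le C/\rho$ and $\|a_x\|_2^2\le C/\rho$. Apply (3.3), and then Bernstein's inequality with the bounds of Lemma 3.1. With probability tending to one, for all maximizers and all $x$ in a grid of mesh $1/n$ in $N$,
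$$\Big|\int a_xe\,dy\Big|\le C\Big\{\Big(\frac{\delta^3}\rho\Big)^{1/2}+\frac{\delta^3}{\rho\varepsilon}+\frac{\varepsilon^2(\log n)^2}\rho\Big\}\le C\varepsilon\omega .$$
Since $\|a_x-a_{x'}\|_1\le C|x-x'|/\rho$, the bound extends to all $x\in N$. ∎

**Proof of Lemma 4.2.** The functions $\Delta1_{I'}\,1_{\{D>\rho\}}/D$, $I'\subset I$, have envelope
$$\Phi=\{1_I(l)+1_I(r)\}1_{\{D>\rho\}}/D.$$
Each is a fixed function times a difference of indicators of intervals, so the uniform entropy integral is bounded, independently of $n$ and $I$. By (A.7), $P\Phi^2\le Cw|I|$. Also $\|\Phi\|_\infty^2/n\le4/(n\rho^2)\le Cwd$.

The maximal inequality in [21], Theorem 2.14.1, followed by Rosenthal's inequality, gives
$$E\sup_{I'\subset I}|\xi_n(1_{I'})|^i\le C_in^{-i/2}E(\mathbb P_n\Phi^2)^{i/2}\le C_i(w|I|/n)^{i/2}.$$
Since $w/n=\zeta^2/d$, this is (4.2).

Now restrict $s$ to $[-A,A]$. No interval with $D>\rho$ has both endpoints within distance $Ad$ of $x_0$. So for intervals $I_1,I_2$ in this window,
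$$P[\Delta1_{I_1}\Delta1_{I_2}/D^2;D>\rho]=\int_{I_1\cap I_2}w_\rho\,dx=\{1+o(1)\}\,w|I_1\cap I_2| .$$
The means are negligible by (A.8). Hence the covariance of $W_n$ converges uniformly to that of $W$. The summands of $W_n$ are $O(d/\rho)=o(1)$, so the Lindeberg condition holds for the envelope. With the entropy and envelope bounds above, the central limit theorem for changing classes ([21], Theorem 2.11.22) gives the convergence. ∎

**Proof of Lemma 4.3.** Suppose first that $\gamma=0$. The bound on $e$ is then Lemma 2.3. Since $g$ is Lipschitz and vanishes at $(x_0,x_0)$, the expected number of observations with $D\le\rho$ and an endpoint in $J_0$ is $O(n\eta\rho^3)=o(1)$. So (4.3) follows from (4.1).

From now on let $\gamma>0$, and write $\ell=\log\log n$. Then $\Gamma=(\log n)^{1/10}$, $w\asymp\log n$ and $\log(\rho/\eta)=O(\ell)$.

*Step 1: bounds for short intervals.* Let $N'$ be the interval with the same center as $N$ and twice its length. The number of observations in $N'\times N'$ has mean $n'\asymp(\log n)^{30}$. With probability tending to one, it differs from $n'$ by at most $(n'\ell)^{1/2}$.

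Condition on this number and apply (2.5) to these observations and their conditional law. Since $\log n'\asymp\ell$, we find that, with probability tending to one, (2.5) holds for all $Q\subset N'\times N'$ in $\mathcal Q$ with $\delta^3$ replaced by $C\ell/n$. The same is then true of (A.1) and (A.2).

For a test function $\chi$ with interval $J$, we now have $\pi(s)\le C\eta(s\wedge\rho)^2+C\ell/n$ on the relevant sets. Computing the mean as in (A.8), we obtain
$$\begin{aligned}&\Big|\mathbb P_n\Big[\frac{\Delta\chi}D;\,20\eta<D\le\rho\Big]\Big|+\eta\,\mathbb P_n\Big[\frac{1_J(l)+1_J(r)}{(D\vee\eta)^2};\,D\le\rho\Big]\\&\qquad\le C\Big\{\ell\Big(\frac{\ell\eta}n\Big)^{1/2}+\frac\ell{n\eta}+\eta^2\ell+\eta\rho^2\Big\}=o(\zeta).\end{aligned}\tag{A.9}$$
Indeed, after division by $\zeta$ the first three terms are $\ell^{3/2}(\Gamma/w)^{1/2}$, $\ell/\Gamma$ and $\Gamma^2\ell/w$.

Cover $N$ by $O((\log n)^{11})$ subintervals of length $8\eta$, so that each subinterval of $N$ of length $4\eta$ lies in one of them. Apply (4.2) with large $i$, Markov's inequality and a union bound. With probability tending to one,
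$$|\xi_n(\chi)|\le\tfrac12\zeta\Gamma^2=\tfrac12w\eta^2 \tag{A.10}$$
for all test functions with $|J|\le4\eta$.

*Step 2: the bound on $e$.* Put $e_1(x)=e(x)-\eta|x-x_0|/(4\rho)$, and suppose that $\sup_Ne_1>3\eta$. Choose $\tau\in N$ with
$$e_1(\tau)>\max\{3\eta,\ \sup_Ne_1-\eta/2\}.$$
Lemma 2.3 gives $|\tau-x_0|\le\rho\varepsilon/\eta=o(|N|)$, so $[\tau-2\rho,\tau+2\rho]\subset N$. Hence (2.6) holds with $m=0$ and $\beta=1$.

Take $\chi$ from Lemma 2.2. Wherever $\chi>0$, we have $e>\eta$. Therefore $\chi(x_0)=0$ and $\int\chi e\ge\eta^2$. Use (2.7) and (A.9) for $D\le\rho$, and (4.1) and (A.10) for $D>\rho$. Then (2.4) gives
$$0\le S(\chi)\le\tfrac12w\eta^2-w\eta^2+o(\zeta)<0,$$
a contradiction. So $e\le4\eta$ on $[x_0-2\rho,x_0+2\rho]$. The lower bound follows by reflection.

*Step 3: proof of (4.3).* The expected number of observations with $D\le20\eta$ and an endpoint in $J_0$ is $O(n\eta^3)=O(\Gamma^3/w)=o(1)$. We may therefore assume that there are none.

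If $20\eta<D\le\rho$ and an endpoint lies in $J_0$, Step 2 gives $|\Delta e|\le8\eta$. So $|1/\Delta F-1/D|\le C\eta/D^2$. By (A.9), $\mathbb P_n[\Delta\chi/\Delta F;D\le\rho]=o(\zeta)$. Together with (4.1), this proves (4.3). ∎

**Proof of Lemma 4.4.** Fix $z$, put $v=x_0+zd$, and let $F$ be a corresponding restricted MLE. For large $n$ we have $|v-x_0|<\min(\delta,\eta)$, so Lemma 4.3 applies. With probability tending to one, it gives
$$F(x_0-5\eta)<v<F(x_0+5\eta).$$
Put $V_n(s)=W_n(s)+s^2/2-zs$. For an interval $I\subset J_0$ with endpoints $x_0+s_1d\le x_0+s_2d$,
$$\xi_n(1_I)-w\int_I(v-x)\,dx=\zeta\{V_n(s_2)-V_n(s_1)\}+o(\zeta). \tag{A.11}$$
Including or excluding the endpoints changes the left side by at most $2/(n\rho)=o(\zeta)$, because the observed endpoints in $(0,1)$ are almost surely distinct.

For $0\le s\le5\Gamma$, let $\chi=1_{\{F\ge v\}}-1_{(x_0+sd,1]}$. This is the indicator of an interval in $J_0$ containing $x_0$, on which $e(x)\ge v-x$. By (2.4), (4.3) and (A.11),
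$$\Lambda_n(z)\le S(\chi)/\zeta\le V_n(s)-\inf_{[-5\Gamma,0]}V_n+o(1).$$
For $-5\Gamma\le s\le0$, let $\chi=1_{[x_0+sd,1]}-1_{\{F>v\}}$. This is the indicator of an interval in $J_0$ containing $x_0$, on which $e(x)\le v-x$. Applying (2.4) to $-\chi$, we get
$$\Lambda_n(z)\ge S(\chi)/\zeta\ge\inf_{[0,5\Gamma]}V_n-V_n(s)-o(1).$$
The errors are uniform in $s$. Optimizing both bounds gives
$$\Lambda_n(z)=\inf_{[0,5\Gamma]}V_n-\inf_{[-5\Gamma,0]}V_n+o_p(1).$$

By (4.2) with $i=2$ on dyadic intervals, for $A\ge1$,
$$\Pr\big\{|W_n(s)|>s^2/4\text{ for some }s\text{ with }A\le|s|\le5\Gamma\big\}\le CA^{-3}.$$
The same bound holds for $W$ on $\{|s|\ge A\}$. If also $A\ge4|z|$, then outside these events all the infima may be restricted to $[-A,A]$. We apply Lemma 4.2 and the continuous mapping theorem, jointly for finitely many $z$, and then let $A\to\infty$. ∎

**The case $F_0(M)<1$.** Put $p=F_0(M)$. On the uniform scale, all endpoints lie in $[0,p)\cup\{1\}$, and $x_0<p$. We set each maximizer equal to $1$ on $[p,1]$. Integrals, and the equation $\mathcal L_\varepsilon\phi=a$, now refer to $(0,p)$. We have $g_2(p)>0$ by (1.2), and (2.2) holds on $[0,p]$.

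Lemmas 2.1 and 2.2 are unchanged. In the proof of Lemma 3.1, the moving upper limit of integration now contributes $O(\|a\|_\infty/\{(p-x)\vee\varepsilon\})$ to $h$. This has integral $O(\|a\|_\infty\log n)$, so the lemma remains valid on $(0,p)$.

The remaining difference is that $F$ may overshoot just to the left of $p$. We assume (2.5) and show that this has a negligible effect.

*Step 1: the uniform bound.* The proof of the lower bound in Lemma 2.3 is unchanged. Its almost touching point $\tau$ lies in $(0,p)$, and its test function equals $1$ on $[\tau-\delta,\tau]\subset(0,p)$. So $e\ge-C\delta\log n$.

For the upper bound, maximize $F-B$ over $[0,p-2\delta]$ only. The proof of (2.7) then covers all inner intervals except those with $l\in J$, $r>p-2\delta$ and $D>20\delta$. On these, the left side of (2.7) is nonpositive, so the inequality holds after adding $C/D$. They have $D\asymp p-\tau$ and empirical mass $O(\delta^2(p-\tau))$, so the extra term contributes $O(\delta^2)$. Hence $e\le C\delta\log n$ on $[0,p-2\delta]$. This proves Theorem 2.1.

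*Step 2: the overshoot.* Suppose that $x<p$ and $F(x)=p+u$, with $u\ge\varepsilon/8$. Let $\varphi$ be the ramp on $[p+u/2,p+u]$, and put $\chi=\varphi\circ F-1_{[p,1]}$. By Step 1, $\chi$ vanishes outside $(p-2\delta,p)$. It equals $1$ on $[x,p)$.

Intervals with $D\le20\delta$ contribute at most $C\delta^3/u\le C\delta^2$ to $S(\chi)$. Now let $D>20\delta$. If $\chi(r)>0$, then $\Delta F\ge D$, by Step 1. If $\chi(l)>0$, then $r=1$ and $\Delta F\le D-u/2$. By (2.4), and then (A.2), (2.5) and (2.1),
$$0\le\mathbb P_n[\Delta\chi/D;D>20\delta]-\frac u2\,\mathbb P_n[\chi(l);r=1]+C\delta^2\le C\delta^2\log n-cu(p-x).$$

Put $\bar F=F\wedge(p+\varepsilon/8)$ on $[0,p)$, and $\bar F(1)=1$. Then $|\bar F(x)-x|\le\varepsilon/4$. By the last display, $0\le F-\bar F\le Z$ on $[0,p)$, where
$$Z(x)=\min\Big\{1,\frac{C\delta^2\log n}{p-x}\Big\}1_{\{x>p-2\delta\}},\qquad\int_0^pZ\,dx\le C\delta^2(\log n)^2\le C\varepsilon^2 .$$

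*Step 3: replacing $F$ by $\bar F$.* If $r<p$ and $D>\varepsilon$, then $F(l)=\bar F(l)$ and
$$0\le1/\Delta\bar F-1/\Delta F\le CD^{-1}\min\{1,Z(r)/D\}.$$
The function $Z$ is monotone on $[0,p)$. So, by (2.5), the intervals with $s<D\le2s$, where $s\ge\varepsilon$, contribute at most $Cs^{-1}(s\int Z+\delta^3)\le C\varepsilon^2$ to the empirical mean of this difference. Summing over dyadic $s$ gives $O(\varepsilon^2\log n)$.

In the proof of Lemma 3.2, take $x\le p$ and choose the ramp on a subinterval of $[0,p]$. Then $\varphi\circ F=\varphi\circ\bar F$ at all endpoints. Also $\Delta(\varphi\circ F)=0$ if $r=1$ and $F(l)\ne\bar F(l)$. So in the equation $S(\varphi\circ F)=\lambda_\pm$ we may replace $\Delta F$ by $\Delta\bar F$ for all $D>\varepsilon$, at a cost $O(\varepsilon^2\log n)$. The rest of that proof uses only monotonicity and the uniform bound. Hence (3.6) holds for the error of $\bar F$ and $0<x\le p$.

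In the proof of Theorem 3.1, we now use
$$\Delta\phi\,1_{\{D>\varepsilon\}}=\int_0^pH_x\phi'(x)\,dx-\phi(p-)H_p .$$
Since $|\phi(p-)|\,\Omega(p)\le C\|a\|_\infty$, this gives (3.3) for $\bar F$. Since $\int_0^p|F-\bar F|\le C\varepsilon^2$, we obtain (3.3) for $F$. Theorem 3.1, Corollary 3.1 and Theorem 4.2 follow as before.

In Lemma 4.1, replacing $F$ by $\bar F$ affects only intervals with $l\in J$ and $p-2\delta<r<p$. The cost is at most $C\,\mathbb P_n[Z(r);\,l\in J,\ r<p]=O(\varepsilon^3)$. The proof applies to $\bar F$, which equals $F$ on $N$, so (4.1) holds. Lemmas 4.2–4.4 use only (4.1), (2.4) and the behavior of $F$ near $x_0$. Theorem 4.1 therefore holds as well. ∎
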